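\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\def\k{\Bbbk}
\def\K{\mathbb K}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\Gm{\mathbb G_m}
\def\O{\mathbb O}
\def\cO{\overline{\mathbb O}}
\def\tO{\widetilde{\mathbb O}}
\def\bR{\overline R}
\def\g{\mathfrak g}
\def\h{\mathfrak h}
\def\q{\mathfrak q}
\def\t{\mathfrak t}
\def\z{\mathfrak z}
\def\A{\mathcal A}
\def\U{\mathcal U}
\def\Oc{\mathcal O}
\def\Sc{\mathcal S}
\def\Zc{\mathcal Z}
\def\St{\mathrm{St}}
\def\GL{\mathrm{GL}}
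\def\SL{\mathrm{SL}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Quant}{Quant}
\DeclareMathOperator{\Aut}{Aut}

\title[The orbit method in good characteristic]{Quantization of nilpotent covers and the orbit method in good characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a standard reductive group over an algebraically closed field of characteristic $p>0$. We classify the Hamiltonian quantizations of the ring of functions on every equivariant cover of every nilpotent coadjoint orbit of $G$. They are parameterised by the characters of a Levi subalgebra modulo the Namikawa Weyl group, and all of them lift to characteristic zero. For odd $p$ we deduce a modular orbit method: a bijection between covers of arbitrary coadjoint orbits and quantizations of nilpotent covers. The main step is to show that Losev's universal quantization has a model over the Witt vectors which remains universal modulo $p$.
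\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the paper}

Fix an algebraically closed field $\k$ of characteristic $p>0$ and a connected reductive $\k$-group $G$ with Lie algebra $\g$. We assume that $G$ is \emph{standard} \cite[\S6.3]{Ja1}: the prime $p$ is good, the derived group is simply connected, and $\g$ carries a non-degenerate invariant bilinear form.

A \emph{cover} of a coadjoint orbit $\O=G\cdot\chi$ is a homogeneous space $\tO=G/H$, with $H$ open in $G^\chi$, together with its finite \'etale map to $\O$. It is a \emph{nilpotent cover} if $\chi$ is nilpotent. In that case $\k[\tO]$ is a graded Poisson algebra, with $\g$ in degree $2$. A \emph{Hamiltonian quantization} of $\k[\tO]$ consists of a filtered $G$-algebra $\A$ whose commutator has degree $-2$, an equivariant graded Poisson isomorphism $\iota:\k[\tO]\to\gr\A$, and an equivariant filtered homomorphism $\Phi:U(\g)\to\A$ lifting the comoment map. The set of isomorphism classes of such triples is written $\Quant^G\k[\tO]$.

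Over $\C$ these sets were determined by Losev \cite{Lo} and by Losev, Mason-Brown and Matvieievskyi \cite{LMM}. The answer leads to an orbit method for reductive groups and to a definition of unipotent ideals. Covers cannot be avoided in this theory, since a coadjoint orbit may degenerate to a non-trivial nilpotent cover.

In characteristic $p$, Ambrosio, Topley and Westaway \cite{ATW} recently solved the classification problem for $\GL_N$, where orbit closures are normal and all covers are trivial. In other types they treat rigid orbits with normal closure, with six orbits excluded. Here we solve the problem for all standard groups and all nilpotent covers.

\subsection{Statement of the results}

Let $T\subseteq G$ be a maximal torus, with Lie algebra $\t$ and Weyl group $W_G$, and let $\rho$ be the half-sum of a set of positive roots. Characters of $U(\g)^G$ are labelled by orbits of the dot-action of $W_G$ on $\t^*$.

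The nilpotent covers of $G$ correspond bijectively to those of the complex group with the same root datum (Section~\ref{ss:covers}). To a complex nilpotent cover, \cite{LMM} attaches the following data.
\begin{itemize}
\item A Levi subgroup $L\supseteq T$, from a birationally rigid cover of which it is birationally induced.
\item The Namikawa Weyl group $W\subseteq N_G(L)/L$.
\item The infinitesimal character $\gamma$ of its unipotent ideal. This is a rational weight, computed in all cases in \cite{LMM,MM}.
\end{itemize}
Put $\z^*=X^*(L)\otimes\k\subseteq\t^*$.

\begin{TheoremA}
Let $G$ be a standard reductive group and $\tO$ any nilpotent cover.
\begin{enumerate}
\item There are an action $\bullet$ of $W$ on $\z^*$ by affine transformations and a bijection
\[
\z^*/W_\bullet\xrightarrow{\ \sim\ }\Quant^G\k[\tO],\qquad \zeta\longmapsto\A_\zeta .
\]
\item There is $\nu_0\in\t^*$ such that $\A_\zeta$ has central character $\nu_0+\zeta$ for all $\zeta$. If $p$ is odd, then $\gamma$ is $p$-integral, and one can take for $\bullet$ the natural linear action and for $\nu_0$ the reduction of $\gamma-\rho$.
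\item The algebras $\A_\zeta$ are fibres of one flat family, whose base is an affine space over the Witt vectors of $\k$. In characteristic zero this family is Losev's universal quantization. In particular, every Hamiltonian quantization of $\k[\tO]$ lifts to characteristic zero.
\end{enumerate}
\end{TheoremA}

For $\GL_N$ this is the main theorem of \cite{ATW}; see Remark~\ref{R:GL}. For $\tO=\O$ it describes the Hamiltonian quantizations of the normalisation of any nilpotent orbit closure. If $G$ is semisimple, it shows that $\k[\tO]$ has exactly one Hamiltonian quantization if and only if the corresponding complex cover is birationally rigid.

Let $\mathfrak Q(G)$ be the set of isomorphism classes of pairs $(\A,\Phi)$ which underlie a Hamiltonian quantization of some nilpotent cover. Here isomorphisms are equivariant, filtered and compatible with $\Phi$.

\begin{TheoremB}
Let $G$ be a standard reductive group and let $p$ be odd. There is a natural bijection
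\[
\{\text{covers of coadjoint $G$-orbits}\}/\!\cong\ \xrightarrow{\ \sim\ }\ \mathfrak Q(G),
\]
which sends a nilpotent cover to its quantization $\A_0$.
\end{TheoremB}

Taking $\ker\Phi$ attaches a completely prime $G$-stable ideal of $U(\g)$ to each cover of a coadjoint orbit. For nilpotent covers these are modular counterparts of the unipotent ideals. The restriction to odd $p$ matters only in type $\mathsf A$, since $2$ is bad in all other types.

\subsection{Sketch of proof}

We work over the ring $R$ of Witt vectors of $\k$. Let $n=\dim\z^*$. In characteristic zero, deformations of the cover are unobstructed and depend on $n$ parameters. The central point is that in characteristic $p$ there are at most $n$ independent first order deformations (Theorem~\ref{T:bound}). This bound rules out $p$-torsion in the obstructions, so a universal family can be built over $R$ one degree at a time. Its base is finite over the Harish-Chandra centre, and we identify it by taking an integral closure.

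The bound has two ingredients. First, $X=\Spec\k[\tO]$ is Frobenius split and strongly $F$-regular (Theorems~\ref{T:split} and~\ref{T:Freg}). To find the splitting we compute the trace of a Cartier operator by counting points over a finite field, and use the vanishing of the Steinberg character on non-trivial unipotent elements. Second, the splitting yields a vanishing theorem for vector fields. It implies that a first order deformation with parameter of degree greater than $2$ is detected on the slices to the orbits of codimension two. These slices are flat families of surfaces over $R$ with at worst rational double points, and there the two characteristics can be compared directly.

\subsection{Related works}

The link between modular quantizations of nilpotent orbits and small modules was proposed in \cite[Remark~5.8]{PT}. The proof in \cite{ATW} follows that route and relies on a description of the one-dimensional modules for finite $W$-algebras of type $\mathsf A$. For recent results on such modules in other types see \cite{GTW}. We do not use finite $W$-algebras. Nor do we use the classification of Frobenius-constant quantizations in \cite{BeKa}, which requires a smooth variety and a cohomological hypothesis.

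The results we import from characteristic zero are due to Namikawa \cite{Na}, Losev \cite{Lo}, Matvieievskyi \cite{Ma}, and Losev, Mason-Brown and Matvieievskyi \cite{LMM}. They are stated in Theorem~\ref{T:zero}, and our two theorems are modelled on them. The idea of bounding deformations by restricting to singularities of codimension two is Namikawa's.

Frobenius splittings were constructed for nilpotent orbit closures of type $\mathsf A$ in \cite{MK}, and for the nilpotent cone in \cite{KLT}. The use of Steinberg matrix coefficients and a Springer isomorphism comes from \cite{KLT}. Theorem~\ref{T:Freg} is a modular form of the theorem of Hinich and Panyushev \cite{Hi,Pa}; we prove it because we know no published reference in the required generality. Our trace computation follows Anderson \cite{An}. The vanishing argument is of the kind introduced in \cite{DI}, and uses the reflexive Cartier operator as in \cite{Ka}.

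\subsection{Layout of the paper}

Section~\ref{S:prelim} sets up integral models. Section~\ref{S:split} proves the results on Frobenius splitting. Section~\ref{S:def} introduces deformations and recalls the theory in characteristic zero. Section~\ref{S:first} bounds the first order deformations. Theorems~A and~B are proved in Sections~\ref{S:quant} and~\ref{S:orbit}.

\section{Preliminaries}\label{S:prelim}

Let $R$ be the ring of Witt vectors of $\k$, let $\K$ be an algebraic closure of its fraction field, and let $\bR$ be the integral closure of $R$ in $\K$. The ring $\bR$ is a valuation ring with residue field $\k$. From now on $G$, $T$, $L$, $\g$, $\t$ and $\z^*=X^*(L)\otimes R$ denote the split forms over $R$. Subscripts indicate base change, and unadorned tensor products are over $R$. We fix an equivariant isomorphism $\g\cong\g^*$ \cite[Lemma~2.1]{AHR}.

\subsection{Centralisers}

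Each nilpotent orbit in $\g_\k^*$ has a representative which lifts to a \emph{balanced} section $\chi\in\g^*$. This means that $\chi$ comes with a cocharacter $\lambda$ of $G$ which is associated to it over both $\k$ and $\K$. Balanced sections realise the Bala--Carter bijection between the nilpotent orbits over the two fields; see \cite[\S1.3, \S3]{AHR}. Let $\g=\bigoplus\g(i)$ be the grading defined by $\lambda$, and let $P$ be the parabolic subgroup with Lie algebra $\g(\geq0)$. Then $G^\chi\subseteq P$. Let $Q$ be the centraliser of $\lambda$ in $G^\chi$, and $\q=\Lie Q$.

By Hardesty's theorem \cite{Har}, $G^\chi$ is smooth and its two geometric fibres have isomorphic component groups. On each fibre $Q$ is a Levi factor of $G^\chi$. It follows from \cite[Proposition~3.1.3]{Co} that $Q^\circ$ is a reductive group scheme and that $\pi_0:=G^\chi/(G^\chi)^\circ=Q/Q^\circ$ is a finite constant group.

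\begin{Lemma}\label{L:cent}
\begin{enumerate}
\item There is a finite subgroup $\Gamma_\chi\subseteq Q(R)$ of order prime to $p$ which maps onto $\pi_0$.
\item If $Q'\subseteq Q$ is the preimage of a subgroup of $\pi_0$, then $\dim(\q_\k^*)^{Q'}\leq\dim(\q_\K^*)^{Q'}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We use the list of centralisers in characteristic zero \cite[\S13.1]{Ca}. For adjoint groups, only bad primes divide the orders of the component groups. The component group of the centre of $G_\K$ has order prime to $p$, since $G_\k$ is standard. Hence $\ell=|\pi_0|$ is prime to $p$.

The stabiliser in $Q(R)$ of a Borel pair of $Q^\circ$ is an extension of $\pi_0$ by the group of $R$-points of a split torus. The latter group is $\ell$-divisible, so the extension class comes from its finite $\ell$-torsion subgroup. This gives (1).

Let $\pi_1$ be the quotient of the cocharacter lattice of $Q^\circ$ by the coroot lattice. Restriction to a maximal torus embeds $(\q_\k^*)^{Q^\circ}$ in $\Hom(\pi_1,\k)$, and identifies $(\q_\K^*)^{Q^\circ}$ with $\Hom(\pi_1,\K)$. As $p\nmid\ell$, part (2) follows once $\pi_1$ has no $p$-torsion.

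The torsion subgroup of $\pi_1$ is the fundamental group of $[Q^\circ,Q^\circ]$, so we may take $G$ simple and simply connected, and $\chi\neq0$. In type $\mathsf A$ this fundamental group is trivial, and in types $\mathsf B$, $\mathsf C$, $\mathsf D$ it is a $2$-group. In the exceptional types $p\geq5$, so $p$-torsion could only come from a factor of type $\mathsf A_{m-1}$ with $p\mid m$. The factors which occur have $m\in\{2,3,4,6\}$, or $m=5$ in type $\mathsf E_8$, where $5$ is bad.
\end{proof}

\subsection{Transverse slices}

Let $\eta$ be a balanced section whose orbit has dimension $r$. Choose a graded $\Gamma_\eta$-stable complement $\mathfrak v$ to $\g\cdot\eta$ in $\g^*$, and put $\Sc_\eta=\eta+\mathfrak v$. The \emph{Kazhdan grading} on $S(\g)$ places $\g(i)$ in degree $i+2$. On any graded $G$-module we define it by adding the weight of the cocharacter to the given degree.

\begin{Lemma}\label{L:slice}
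\begin{enumerate}
\item The Kazhdan action contracts $\Sc_\eta$ to $\eta$, and the action map $G\times\Sc_\eta\to\g^*$ is smooth.
\item The ideal of $\Sc_\eta$ is generated by Kazhdan homogeneous affine functions $f_1,\dots,f_r$ whose degrees add up to $r$.
\item On a $G$-equivariant $S(\g)$-module $M$, the Koszul complex of $f_1,\dots,f_r$ resolves $M/(f)M$. In particular, $M\mapsto M/(f)M$ is exact on such modules.
\item Over $\k$, every point of $\Sc_\eta$ has an orbit of dimension at least $r$. The inequality is strict for nilpotent points other than $\eta$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Since $\mathfrak v^*\cong\g^\eta\subseteq\g(\geq0)$, the ring $R[\Sc_\eta]$ is generated in degrees at least $2$. The action map is smooth along $(1,\eta)$, hence everywhere by equivariance and contraction. This proves (1).

For (2), take the functions $x-\eta(x)$, with $x$ in a homogeneous basis of the annihilator of $\mathfrak v$. The form $\eta([x,y])$ is non-degenerate on this annihilator, and it pairs elements whose Kazhdan degrees add up to $2$.

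After tensoring with $R[G]$, equivariance identifies the Koszul homology with $\operatorname{Tor}_\bullet^{S(\g)}(M,R[G\times\Sc_\eta])$. So (3) follows from (1).

By (1), an orbit of dimension $r'$ which meets $\Sc_\eta$ does so in dimension $r'-r$. For a nilpotent orbit the intersection is stable under the contracting action. This proves (4).
\end{proof}

The same statements hold over a finite field of definition, for any rational nilpotent point $\eta$ and any graded complement $\mathfrak v$. Indeed, $\eta$ has a rational associated cocharacter by Lang's theorem.

\subsection{Nilpotent covers}\label{ss:covers}

Fix a balanced section $\chi$, and let $\O=G/G^\chi$ have relative dimension $d$. The morphism
\begin{equation}\label{eq:JM}
\pi:Y=G\times^P\g(\geq2)\longrightarrow\g\cong\g^*
\end{equation}
is proper, and $Y$ contains $\O$ as an open subscheme. On each geometric fibre $\pi$ is a resolution of the orbit closure, and an isomorphism over the orbit \cite[\S8.8]{Ja2}. Thus $\O$ is open in $\cO=\pi(Y)$, and its complement has codimension at least $2$ in each fibre.

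Fix the preimage $H\subseteq G^\chi$ of a subgroup of $\pi_0$, and set
\[
\tO=G/H,\qquad A=\Gamma(\tO,\Oc),\qquad X=\Spec A,\qquad \h=\Lie H.
\]
Every nilpotent cover over $\k$ or $\K$ arises in this way, which gives the bijection used in the introduction. The group $\Aut(\tO/\O)=N_{G^\chi}(H)/H$ is the same over both fields.

The scheme $X$ is the normalisation of $\cO$ in $\tO$, so $A$ is a normal domain, finite over $S(\g)$. Right translation by $\lambda$ gives a grading of $A$ with $\g$ in degree $2$, and the Kazhdan action fixes the base point $x_0\in\tO$. The grading is non-negative, $A_0=R$, and each $A_i$ is free of finite rank. The Kirillov--Kostant form $\omega$ on $\tO$ has degree $2$. Its Pfaffian $\Omega$ is a nowhere vanishing invariant $d$-form of degree $d$.

We write $A_\k=\k[\tO_\k]$ and $X_\k=\Spec A_\k$. Proposition~\ref{P:bc} will show that this agrees with base change. For a balanced section $\eta$ with $\eta_\k\in\cO_\k$, put
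\[
\Sigma_\eta=X\times_{\g^*}\Sc_\eta,\qquad \Sigma_{\eta,\k}=X_\k\times_{\g^*}\Sc_\eta .
\]
The maps $G\times\Sigma_\eta\to X$ and $G\times\Sigma_{\eta,\k}\to X_\k$ are smooth. Hence these slices are normal, and $\Sigma_{\eta,\k}$ is a disjoint union of cones of dimension $d-r$ for the Kazhdan grading. By Lemma~\ref{L:slice}(2),
\begin{equation}\label{eq:can}
\text{the canonical module of $\Sigma_{\eta,\k}$ is free on a generator of degree $d-r$,}
\end{equation}
namely $\Omega/(df_1\wedge\dots\wedge df_r)$.

\subsection{The Harish-Chandra centre}\label{ss:centre}

Put $Z=U(\g)^G$. The $G_\k$-modules $S^i(\g_\k)$ have good filtrations \cite[II.4.22]{Ja3}. By Nakayama's lemma, $H^1(G,S^i(\g))=0$. Therefore
\[
Z\otimes\k=U(\g_\k)^{G_\k},\qquad \gr Z=S(\g)^G,\qquad (\gr Z)\otimes\k=S(\g_\k)^{G_\k}.
\]
The invariants of positive degree define the nilpotent cone, which meets $\t_\k^*$ only in $0$. Hence $R[\t^*]$ is finite over $\gr Z$ via restriction, and finite over $Z$ via the Harish-Chandra homomorphism.

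\section{Frobenius splitting of nilpotent covers}\label{S:split}

\subsection{A trace formula}\label{ss:trace}

In this subsection $\k=\overline{\F}_p$ and $\tO=\O$. Choose $q=p^a$ such that $\chi$, $\lambda$ and the isomorphism $\g\cong\g^*$ are defined over $\F_q$, and let $A_q=\F_q[\O]$. The $a$-th iterate $\mathcal C$ of the Cartier operator on top forms \cite[\S1.3]{BK} defines an $\F_q$-linear map $c:A_q\to A_q$ by $\mathcal C(u\Omega)=c(u)\Omega$. It satisfies $c(h^qu)=hc(u)$. For the usual grading, and for every Kazhdan grading,
\begin{equation}\label{eq:cdeg}
c\ \text{ sends degree $m$ to degree }\ (m+d)/q-d .
\end{equation}

Call an endomorphism of a vector space \emph{nuclear} if it is locally nilpotent modulo some finite-dimensional stable subspace. Its trace is then defined on any such subspace. Nuclearity passes to stable subquotients, and the trace is additive in exact sequences. By \eqref{eq:cdeg}, the operator $c\circ g:u\mapsto c(gu)$ is nuclear for every $g\in A_q$.

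\begin{Proposition}\label{P:trace}
For $g\in\F_q[\cO]$ we have $\displaystyle\tr(c\circ g)=\sum_{y\in Y(\F_q)}g(\pi(y))$.
\end{Proposition}

\begin{proof}
Write $\tau(g)=\tr(c\circ g)$.

\smallskip\noindent\textbf{Step 1:} There is a function $w:\cO(\F_q)\to\F_q$ with $\tau(g)=\sum_x w(x)g(x)$.

For $h\in\F_q[\cO]$ we have $c\circ h^qg=h\circ c\circ g$. Apply cyclicity of the trace to the maps $h$ and $c\circ g$ between the spaces of elements of degree at most $N$ and at most $N+\deg h$, for large $N$. This gives $\tau(h^qg)=\tau(hg)$. So $\tau$ vanishes on the ideal generated by all $h^q-h$, which is the ideal of the finite set $\cO(\F_q)$.

\smallskip\noindent\textbf{Step 2:} For $\eta\in\cO(\F_q)$,
\begin{equation}\label{eq:w}
\sum_{x\in(\Sc_\eta\cap\cO)(\F_q)}w(x)=\begin{cases}1&\text{if }\eta\in\O,\\0&\text{otherwise.}\end{cases}
\end{equation}

Let $f_1,\dots,f_r$ be the equations of $\Sc_\eta$, and put $f_I=\prod_{i\in I}f_i$. The left-hand side equals
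\[
\tau\Big(\prod_i(1-f_i^{q-1})\Big)=\sum_I(-1)^{|I|}\tau(f_I^{q-1}).
\]
The cohomological Koszul complex has one copy of $A_q$ for each subset $I$, and the operators $c\circ f_I^{q-1}$ form an endomorphism of this complex. As $r$ is even, Lemma~\ref{L:slice}(3) shows that the sum is the trace of the operator induced by $c\circ(f_1\cdots f_r)^{q-1}$ on $A_q/(f)$.

By \eqref{eq:cdeg} and Lemma~\ref{L:slice}(2), this operator sends Kazhdan degree $m\geq0$ to degree $(m-(q-1)(d-r))/q$. If $r<d$ it is locally nilpotent, and the trace is zero. If $r=d$, then $A_q/(f)=\F_q$ and the $f_i$ are local coordinates on $\O$ at $\eta$. The formula for the Cartier operator in coordinates then shows that the operator is the identity.

\smallskip\noindent\textbf{Step 3:} The function $x\mapsto|\pi^{-1}(x)(\F_q)|$ also satisfies \eqref{eq:w}.

This is clear for $\eta\in\O$. Otherwise $Y'=\pi^{-1}(\Sc_\eta)$ is smooth and proper over $\Sc_\eta$, so each of its points has a limit under the contracting action. By Bia{\l}ynicki-Birula's theorem, the points with a given rational limit $y$ form an affine space over $\F_q$.

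Suppose this space is a point. Then $Y'$ has homogeneous local coordinates of non-positive degree at $y$, so all functions of positive degree vanish near $y$. Thus a component of $Y'$ lies over $\eta$. This is impossible, because $G\times Y'\to Y$ is open and $\O$ is dense in $Y$. Hence $q$ divides $|Y'(\F_q)|$.

\smallskip
By Lemma~\ref{L:slice}(4), the equations \eqref{eq:w} determine $w$ by descending induction on the dimension of the orbit. So $w(x)=|\pi^{-1}(x)(\F_q)|$ in $\F_q$.
\end{proof}

\subsection{The splitting}

\begin{Theorem}\label{T:split}
The variety $X_\k$ is Frobenius split.
\end{Theorem}

\begin{proof}
We find a function $g$ on $\cO_\k$ with $\mathcal C(g\Omega)=\Omega$. Then $c\circ g$ splits an iterate of the Frobenius map, and therefore the Frobenius map itself splits. The required identity is preserved by field extension and by \'etale pullback. So we may work in the setting of Section~\ref{ss:trace}, and we extend $c$ linearly to $A_\k$.

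Let $G'$ be the derived group of $G_\k$ and $T'=T\cap G'$. Let $\sigma$ be a Springer isomorphism from the nilpotent cone to the unipotent variety of $G'$ \cite[\S9]{BR}. Let $\Delta\in\k[\cO_\k]$ be the pullback under $\sigma$ of the diagonal matrix coefficient of the highest weight vector in the simple module $L(\rho)$. Let $M\subseteq A_\k$ be the finite-dimensional $G'$-module of elements of degree at most $\deg\Delta$. Enlarge $q$ so that $\sigma$ is defined over $\F_q$ and no non-zero weight of $M$ lies in $qX^*(T')$.

Put $g=\Delta^{q-1}$ and $\phi=c\circ g$. Comparing on the big cell, we see that $g(x)=\langle v^*,\sigma(x)v\rangle$, where $v$ is a highest weight vector of the Steinberg module $\St=L((q-1)\rho)$ and $v^*$ is the dual weight vector.

\smallskip\noindent\textbf{Step 1:} $\tr\phi=1$.

The element $\sum_{y\in Y(\F_q)}\sigma(\pi(y))$ is central in $\mathbb Z[G'(\F_q)]$ and is supported on unipotent elements. The module $\St$ is the reduction of the ordinary Steinberg representation, whose character vanishes on non-trivial unipotent elements \cite[Chapter~6]{Ca}. So the sum of any non-trivial unipotent class acts on $\St$ by zero. By Proposition~\ref{P:trace},
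\[
\tr\phi=|\pi^{-1}(0)(\F_q)|=|(G/P)(\F_q)|=1\quad\text{in }\F_q.
\]

\noindent\textbf{Step 2:} $\phi(M)\subseteq\k$.

Let $F$ be the $q$-th power Frobenius endomorphism of $G'$. Naturality of the Cartier operator gives $c(h\cdot u)=F(h)\cdot c(u)$ for $h\in G'$. Consider the image $N$ of
\[
\St^*\otimes_\k\St\otimes_\k M\longrightarrow A_\k,\qquad \xi\otimes s\otimes u\longmapsto c\big(\langle\xi,\sigma(-)s\rangle u\big).
\]
This map is equivariant when $G'$ acts on the target through $F$. For that action $N^*$ embeds in the $T'$-module
\[
\Hom_{\ker F}(\St\otimes_\k M,\St)\cong\Hom_{T'\cap\ker F}(M,\k).
\]
For the isomorphism, recall that as a module for $\ker F$ the module $\St$ is induced from the character $(q-1)\rho$ of the Frobenius kernel of the negative Borel subgroup. It is also free on $v$ over the Frobenius kernel of the unipotent radical of that subgroup \cite[II.3.18]{Ja3}.

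By the choice of $q$, the torus $T'$ acts trivially on the right-hand side. So $T'$ acts trivially on $N$, and hence so does $G'$. As $G'$ is transitive on $\O_\k$, we obtain $\phi(M)\subseteq N\subseteq\k$.

\smallskip
By \eqref{eq:cdeg}, $\phi$ is locally nilpotent modulo $M$. The two steps now give $\phi(1)=\tr\phi=1$.
\end{proof}

\subsection{Singularities and base change}

We use the following facts about varieties over $\k$; see \cite{MP,ST}. Strongly $F$-regular varieties are Cohen--Macaulay. Both $F$-purity and strong $F$-regularity are local in the smooth topology. The test ideal defines the locus where strong $F$-regularity fails and is stable under all $p^{-1}$-linear maps. It is radical in the $F$-pure case.

\begin{Theorem}\label{T:Freg}
The variety $X_\k$ and all the slices $\Sigma_{\eta,\k}$ are strongly $F$-regular and Gorenstein.
\end{Theorem}

\begin{proof}
We use a degree argument in the style of \cite{FW}. Suppose that $X_\k$ is not strongly $F$-regular at a point over $\eta$, and take the orbit of $\eta$ of largest possible dimension $r$. Then $r<d$. By Lemma~\ref{L:slice}(4), some component $\Spec E$ of $\Sigma_{\eta,\k}$ fails to be strongly $F$-regular exactly at its vertex. It is $F$-pure by Theorem~\ref{T:split}, so its test ideal is $E_{>0}$.

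The generator in \eqref{eq:can} turns the Cartier operator into a generator $c_E$ of the module of $p^{-1}$-linear maps $E\to E$. By $F$-purity, $c_E(b)=1$ for some homogeneous $b$. Its degree is $(p-1)(d-r)>0$. So $c_E$ does not preserve the test ideal, a contradiction.

Finally, these varieties are Cohen--Macaulay with free canonical module, hence Gorenstein.
\end{proof}

\begin{Proposition}\label{P:bc}
For every $R$-module $M$ we have $A\otimes M=\Gamma(\tO,\Oc\otimes M)$. In particular, $A\otimes\k=A_\k$.
\end{Proposition}

\begin{proof}
By d\'evissage and passage to direct limits it is enough to treat $M=\k$. The finite map $X_\k\to X\otimes\k$ is an isomorphism over $\O_\k$. We argue by descending induction on the boundary orbits. By Lemma~\ref{L:slice}(1), it suffices to show that $E/pE\to E'$ is bijective, where $E=R[\Sigma_\eta]$ and $E'=\k[\Sigma_{\eta,\k}]$.

Let $\Sigma^\circ\subseteq\Sigma_\eta$ be the complement of the zero locus of $E_{>0}$. By induction, $\Sigma^\circ\otimes\k$ is the complement of the vertices in $\Sigma_{\eta,\k}$. Since $d-r\geq2$, normality shows that $E$ and $E'$ are the rings of functions on these two open sets. Hence there is an exact sequence
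\[
0\to E/pE\to E'\to H^1(\Sigma^\circ,\Oc)\xrightarrow{\ p\ }H^1(\Sigma^\circ,\Oc)\to H^1(\Sigma^\circ\otimes\k,\Oc).
\]
If $d-r>2$, the last term vanishes because $E'$ is Cohen--Macaulay. If $d-r=2$, it is concentrated in degrees at most $-2$, by \eqref{eq:can} and local duality.

Each graded piece of $H^1(\Sigma^\circ,\Oc)$ is a cohomology group of a coherent sheaf on $\operatorname{Proj}E$, and so is finitely generated over $R$. By Nakayama's lemma the pieces of non-negative degree vanish. As $E'$ is non-negatively graded, the result follows.
\end{proof}

\begin{Corollary}\label{C:rigid}
An $R$-linear derivation $A\to A\otimes M$ which vanishes on $\g$ is zero.
\end{Corollary}

\begin{proof}
Its restriction to $\tO$ vanishes, because $\tO\to\g^*$ is unramified.
\end{proof}

\section{Deformations and quantizations}\label{S:def}

\subsection{Hamiltonian deformations}\label{ss:def}

A \emph{base} is a non-negatively graded commutative $R$-algebra $B$ with a chosen element $\hbar\in B_1$. A \emph{deformation} over $B$ consists of:
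\begin{enumerate}
\item[(D1)] a graded associative $B$-algebra $\A$, free as a graded $B$-module, with a rational action of $G$ by graded $B$-algebra automorphisms;
\item[(D2)] an equivariant linear map $\Phi:\g\to\A_2$ with $[\Phi(x),a]=\hbar^2\,x\cdot a$ for $x\in\g$ and $a\in\A$;
\item[(D3)] an isomorphism $\A/B_{>0}\A\cong A\otimes B_0$ of graded $G$-algebras taking $\Phi$ to the comoment map.
\end{enumerate}

\begin{Lemma}\label{L:Rees}
\begin{enumerate}
\item The Rees construction identifies $\Quant^GA_\k$ with the set of isomorphism classes of deformations over $\k[\hbar]$.
\item A deformation over a base with $\hbar=0$ is commutative.
\end{enumerate}
\end{Lemma}

\begin{proof}
Each assertion follows from Corollary~\ref{C:rigid}. In a Hamiltonian quantization, $a\mapsto[\Phi(x),a]-x\cdot a$ is a filtered derivation which kills $\Phi(\g)$. If it were non-zero, its leading term would be a non-zero derivation of $A_\k$ killing $\g$. So (D2) holds.

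Conversely, specialise a deformation over $\k[\hbar]$ at $\hbar=1$. The part of degree $-1$ of the commutator is a biderivation which vanishes on $\g$, so it is zero. The part of degree $-2$ agrees with the Poisson bracket when one argument is in $\g$, so it is the Poisson bracket. This proves (1).

For (2), suppose that $\A/B_{\geq m}\A$ is commutative. Then the commutator induces a biderivation $A\times A\to A\otimes B_m$ which vanishes on $\g$. So $\A/B_{>m}\A$ is commutative.
\end{proof}

Choose a graded $B$-linear identification $\A=A\otimes B$ lifting (D3). The product, the coaction and $\Phi$ form a triple $s$ of $R$-linear maps
\[
A\otimes A\to A\otimes B,\qquad A\to A\otimes R[G]\otimes B,\qquad \g\to A\otimes B .
\]
Write $s=\sum s_m$, where $s_m$ has coefficients in $B_m$. The term $s_0$ is prescribed, and the existence of a unit is automatic.

Let $M$ be an $R$-module placed in degree $m>0$. Write $C^1_m(M)$ for the module of such triples of graded maps with coefficients in $M$, and $C^0_m(M)$ for the module of graded maps $A\to A\otimes M$. The axioms are identities between multilinear maps. Their components in $B_m$ take the form
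\begin{equation}\label{eq:MC}
\partial s_m=\theta_m\quad\text{in }C^2_m(B_m).
\end{equation}
Here $C^2_m$ is the product of the modules of multilinear maps in which the identities take place, $\partial:C^1_m\to C^2_m$ is the linearisation at $s_0$, and $\theta_m$ depends only on $\hbar$ and $s_0,\dots,s_{m-1}$. Changing the identification by $1+u$, with $u\in C^0_m(B_m)$, fixes $s_0,\dots,s_{m-1}$ and adds to $s_m$ a term $\partial u$.

We obtain a complex $C^0_m\to C^1_m\to C^2_m$ of functors. These functors are exact, being products of functors of tensoring with flat modules. Let $D_m(M)$ be the middle cohomology. It classifies the \emph{first order deformations}, meaning those over $R\oplus M$ with $M^2=0$ and $\hbar=0$. By Corollary~\ref{C:rigid}, the map $C^0_m\to C^1_m$ is injective. Hence $D_m$ is left exact.

For a deformation over a graded polynomial ring $\Lambda[\hbar,t_1,\dots,t_n]$, the coefficient of the monomial $t_i$ in $s$ is a cocycle. Its class in $D_{\deg t_i}(\Lambda)$ is the $i$-th \emph{Kodaira--Spencer class}.

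\subsection{Characteristic zero}

Let $n$ be the rank of $\z^*$, and let $\tO_L$ be the birationally rigid nilpotent $L_\K$-cover from which $\tO_\K$ is birationally induced. The following results were proved over $\C$. They are algebraic and so hold over $\K$; topological terms refer to the complex cover.

\begin{Theorem}[\cite{Na,Lo,Ma,LMM}]\label{T:zero}
The group $W$ acts on $\z^*_\K$ as a reflection group. There is a deformation $\U'$ over the polynomial ring $\K[\z^*]^W[\hbar]$, where linear functions on $\z^*$ have degree $2$, with the following properties.
\begin{enumerate}
\item At $\hbar=0$ it is the universal graded Poisson deformation of $X_\K$, with additional parameters shifting $\Phi$ by characters of $\g_\K$.
\item Its fibre at $\zeta\in\z_\K^*$ and $\hbar=1$ has infinitesimal character $\gamma+\zeta$. Here $\gamma$ is the infinitesimal character of the unique Hamiltonian quantization of $\K[\tO_L]$ whose comoment map kills the centre of $\Lie L_\K$.
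\item For each symplectic leaf $\mathcal L\subseteq X_\K$ of codimension two, let $\mathfrak c_{\mathcal L}$ be the Cartan space of the transverse Kleinian singularity. Then
\[
n=\dim(\g_\K^*)^{G}+\dim H^2(X_\K^{\rm reg})+\sum_{\mathcal L}\dim\mathfrak c_{\mathcal L}^{\pi_1(\mathcal L)}.
\]
\item The group $\Aut(\tO/\O)$ acts on the fibres at $\hbar=0$ and on those at $\hbar=1$ by changing the isomorphism in {\rm(D3)}. The two resulting actions on $\z_\K^*/W$ coincide.
\item The ring of functions on any cover of a coadjoint $G_\K$-orbit is a fibre of $\U'$ at $\hbar=0$, for a suitable nilpotent cover $\tO$.
\end{enumerate}
\end{Theorem}

For (1), (3) and (4) see \cite[\S\S2--3]{Lo} and \cite[Chapters~4 and~7]{LMM}; for (2) see \cite[\S8.1]{LMM}; and for (5) see \cite[Chapter~7]{LMM}. A summary is given in \cite[\S2]{MM}.

Let $\mathcal E$ be a set of balanced representatives for the orbits of codimension two in $\cO_\K$. For an affine scheme $\Sigma$, write $T^1(\Sigma)$ for its module of first order flat deformations.

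\begin{Corollary}\label{C:zero}
The Kodaira--Spencer classes of $\U'$ are linearly independent, and
\[
n=\dim(\q_\K^*)^{H\cap Q}+\sum_{\eta\in\mathcal E}\dim T^1(\Sigma_{\eta,\K})^{\Gamma_\eta}.
\]
\end{Corollary}

\begin{proof}
On a first order deformation, a Poisson bracket satisfying $\{\Phi(x),a\}=x\cdot a$ is unique, by Corollary~\ref{C:rigid}. So a tangent direction of $\U'$ which is trivial in our sense is trivial as a Poisson deformation with comoment map. The first claim follows from Theorem~\ref{T:zero}(1).

Since $X_\K^{\rm reg}\setminus\tO_\K$ has codimension at least $2$, we have
\[
H^2(X_\K^{\rm reg})=H^2(\tO_\K)=(\q_\K^*)^{H\cap Q}/(\g_\K^*)^G .
\]
Each leaf $\mathcal L$ of codimension two contains a dense $G$-orbit. So these leaves correspond to the $\Gamma_\eta$-orbits of singular components $\Sigma$ of the slices $\Sigma_{\eta,\K}$, $\eta\in\mathcal E$. The stabiliser of $\Sigma$ in $\Gamma_\eta$ acts on it by graded Poisson automorphisms, and induces the same group of diagram automorphisms as $\pi_1(\mathcal L)$. Now $T^1(\Sigma)$ is equivariantly the tangent space at $0$ of the quotient of $\mathfrak c_{\mathcal L}$ by its Weyl group. A group of diagram automorphisms has fixed spaces of equal dimension on this tangent space and on $\mathfrak c_{\mathcal L}$ \cite[\S8]{Sl}. Apply Theorem~\ref{T:zero}(3).
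\end{proof}

\section{First order deformations}\label{S:first}

\subsection{Restriction to the open orbit}

Let $\A$ be a first order deformation over $R\oplus M$. It is commutative, and $\Spec\A$ is smooth along $\tO$. So $x_0$ lifts to an $(R\oplus M)$-point $x$, which we may take to be Kazhdan graded. Its image in $\g^*$ is $\chi+\nu$, with $\nu:\g\to M$ supported on $\g(m-2)$. Changing $x$ changes $\nu$ by an element of $(\g\cdot\chi)\otimes M$. Therefore $\nu|_\h$ depends only on $\A$, and we obtain a natural map
\[
\delta:D_m(M)\longrightarrow\Hom_R(\h\cap\g(m-2),M).
\]
It is $R$-linear by naturality.

\begin{Lemma}\label{L:delta}
The map $\delta$ is injective. In particular, $D_1=0$ and $D_2(\k)$ embeds in $(\q_\k^*)^{H\cap Q}$.
\end{Lemma}

\begin{proof}
If $\delta(\A)=0$, we can choose $x$ with $\nu=0$. The map $\Spec\A\to\g^*$ is unramified along $\tO$, so $H$ fixes $x$. By Proposition~\ref{P:bc}, the orbit map of $x$ gives a homomorphism
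\[
\A\longrightarrow\Gamma(\tO,\Oc\otimes(R\oplus M))=A\otimes(R\oplus M).
\]
It respects all structures and is the identity modulo $M$, so it trivialises $\A$. For the last statement, note that $\h\subseteq\g(\geq0)$ and that $H(\k)$ permutes the lifts of $x_0$.
\end{proof}

\subsection{A vanishing theorem}

On a normal variety over $\k$, let $\Omega^{[i]}$ be the sheaf of $i$-forms which are regular on the smooth locus. Let $\Zc\subseteq\Omega^{[1]}$ be the subsheaf of closed forms. The Cartier operator on the smooth locus gives a map $C:\Zc\to\Omega^{[1]}$. In the presence of a $\Gm$-action, $C$ divides degrees by $p$.

\begin{Lemma}\label{L:Cartier}
The map $C$ is surjective on the product of an affine space with a strongly $F$-regular Gorenstein surface.
\end{Lemma}

\begin{proof}
The statement is \'etale local. By \cite{Has} and Artin approximation, we may assume that the surface is $\mathbb A^2/\Gamma$, with $\Gamma\subseteq\SL_2$ a finite linearly reductive subgroup scheme. The identity component $\Gamma^\circ$ is diagonalisable, so $V=\mathbb A^l\times\mathbb A^2/\Gamma^\circ$ is toric.

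The sections of $\Omega^{[1]}$ on $V$ are spanned by forms $t^u\,d\log t^v$, where $t^u$ and $t^v$ are characters of the torus. Regularity of such a form along a toric divisor depends on $u$ only through the sign of the order of $t^u$ there. So $t^{pu}d\log t^v$ is also regular. It is closed, and $C$ maps it to $t^ud\log t^v$. This proves the lemma for $V$.

The group $\Gamma/\Gamma^\circ$ has order prime to $p$ and acts freely on $V$ in codimension one. The general case follows by averaging.
\end{proof}

Let $U\subseteq X_\k$ be the union of the orbits of codimension at most $2$, and let $\mathcal T$ be its tangent sheaf.

\begin{Proposition}\label{P:vanish}
Let $m>2$.
\begin{enumerate}
\item $H^1(U,\mathcal T)$ vanishes in degree $-m$.
\item If $\Sigma_{\eta,\k}$ is a surface, it has no non-zero vector fields of Kazhdan degree $-m$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Contraction with $\omega$, or with the generator in \eqref{eq:can}, identifies the tangent sheaf with $\Omega^{[1]}$ and raises degrees by $2$. So in both parts we must prove that a cohomology group of $\Omega^{[1]}$ vanishes in each degree $j<0$.

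On the affine surface in (2), a non-zero form of degree $j$ gives one of degree $pj$, by Lemma~\ref{L:Cartier}. The degrees are bounded below, which proves (2).

We turn to (1). The complement of $U$ has codimension at least $4$ and $X_\k$ is Cohen--Macaulay, so $H^2(U,\Oc)=0$. By Theorem~\ref{T:split}, the sheaf $d\Oc\cong\Oc/\Oc^p$ is a direct summand of the Frobenius pushforward of $\Oc$. It is therefore reflexive, and $H^2(U,d\Oc)=0$.

By Lemma~\ref{L:slice}(1) and Theorem~\ref{T:Freg}, the variety $U$ is \'etale locally of the form in Lemma~\ref{L:Cartier}. So the sequence
\[
0\to d\Oc\to\Zc\xrightarrow{\ C\ }\Omega^{[1]}\to0
\]
is exact on $U$, and $H^1(U,\Zc)_{pj}\to H^1(U,\Omega^{[1]})_j$ is surjective.

There are no non-zero $2$-forms of negative degree on $\tO_\k$. Indeed, the vector fields from $\g$ have degree $0$ and span the tangent bundle, while $A_\k$ is non-negatively graded. As $\Omega^{[1]}/\Zc$ embeds in $\Omega^{[2]}$, the map $H^1(U,\Zc)_{pj}\to H^1(U,\Omega^{[1]})_{pj}$ is injective.

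Consequently, if $H^1(U,\Omega^{[1]})$ is non-zero in degree $j<0$, it is non-zero in all degrees $p^ij$. But this module is finitely generated over $A_\k$, by Grothendieck's finiteness theorem \cite[9.5.2]{BS}, since $\Omega^{[1]}$ is reflexive and $X_\k\setminus U$ has codimension at least $3$. Its degrees are therefore bounded below.
\end{proof}

\subsection{Comparison of the two characteristics}

\begin{Theorem}\label{T:bound}
We have $\sum_m\dim D_m(\k)\leq n$.
\end{Theorem}

\begin{proof}
The slices $\Sigma_\eta$ are flat over $R$. So each orbit of codimension two in $\cO_\k$ is represented in $\mathcal E$. Fix $m>2$.

\smallskip\noindent\textbf{Step 1:} $D_m(\k)$ embeds in $\bigoplus_{\eta\in\mathcal E}T^1(\Sigma_{\eta,\k})_{-m}^{\Gamma_\eta}$.

Let $\A$ be a first order deformation over $\k[\varepsilon]$, with $\deg\varepsilon=m$. By Lemma~\ref{L:slice}(3), its restriction to $\Sc_\eta$ is a flat deformation of $\Sigma_{\eta,\k}$. This restriction is Kazhdan graded and $\Gamma_\eta$-equivariant, which defines the map.

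Suppose that all these restrictions are trivial. The smooth maps $G\times\Sigma_{\eta,\k}\to U$ cover the singular locus of $U$, and they extend to smooth maps between the deformations. The sheaf of local first order deformations commutes with smooth pullback. So $\A$ is locally trivial on $U$, and its restriction to $U$ is given by a class in $H^1(U,\mathcal T)_{-m}$. This class vanishes by Proposition~\ref{P:vanish}(1).

Taking global sections and using normality, we obtain $\A\cong A_\k[\varepsilon]$ as graded algebras. The correction to $\Phi$ takes values in $(A_\k)_{2-m}=0$. The correction to the action of an element of $G(\k)$ is then a derivation killing $\g$, and it vanishes by Corollary~\ref{C:rigid}. So $\A$ is trivial.

\smallskip\noindent\textbf{Step 2:} $T^1(\Sigma_{\eta,\k})_{-m}^{\Gamma_\eta}$ and $T^1(\Sigma_{\eta,\K})_{-m}^{\Gamma_\eta}$ have the same dimension.

By Proposition~\ref{P:bc}, the special fibre of $\Sigma_\eta$ is $\Sigma_{\eta,\k}$. By Theorem~\ref{T:Freg} its components are cones with at worst rational double points, hence graded hypersurfaces in $\mathbb A^3$. Lifting idempotents, generators and the relation, we see that each component of $\Sigma_\eta$ has coordinate ring $E=R[x_1,x_2,x_3]/(h)$, with $h$ and the $x_i$ homogeneous. With the appropriate shifts of grading there is an exact sequence
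\[
0\to\Der_RE\to E^3\xrightarrow{\ (\partial h/\partial x_i)\ }E\to T^1(\Spec E)\to0,
\]
and similarly over $\k$ and $\K$. In degree $-m$ the middle arrow is a map between free $R$-modules of finite rank. It is injective modulo $p$, by Proposition~\ref{P:vanish}(2). Hence $T^1(\Sigma_\eta)_{-m}$ is free over $R$, and its formation commutes with base change. The same holds for its $\Gamma_\eta$-invariants, since $p\nmid|\Gamma_\eta|$.

\smallskip
By Lemmas~\ref{L:delta} and~\ref{L:cent}(2), we have $D_1(\k)=0$ and $\dim D_2(\k)\leq\dim(\q_\K^*)^{H\cap Q}$. Sum over $m$ and apply Corollary~\ref{C:zero}.
\end{proof}

\begin{Corollary}\label{C:exact}
The $R$-module $\bigoplus_mD_m(R)$ is free of rank $n$, and $D_m(M)=D_m(R)\otimes M$ for every $R$-module $M$.
\end{Corollary}

\begin{proof}
By Lemma~\ref{L:delta}, $D_m(R)$ is free of finite rank. Let $x\in D_m(M)$ and let $M'$ be the image of $\delta(x)$. The same lemma shows that $x$ dies in $D_m(M/M')$, so by left exactness $x$ comes from $D_m(M')$. Thus $D_m(M)$ is the union of the $D_m(M')$ over finitely generated $M'\subseteq M$. In particular, $D_m(\K)=D_m(R)\otimes\K$.

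Left exactness also gives an injection $D_m(R)\otimes\k\to D_m(\k)$. By Corollary~\ref{C:zero} and Theorem~\ref{T:bound},
\[
n\leq\sum_m\operatorname{rank}D_m(R)\leq\sum_m\dim D_m(\k)\leq n.
\]
So $D_m(R)\otimes M\to D_m(M)$ is bijective for $M=\k$. Induction and left exactness extend this to modules of finite length. It then holds for all finitely generated modules, and hence for all modules.
\end{proof}

\section{Study of quantizations}\label{S:quant}

\subsection{The universal deformation over the Witt vectors}

\begin{Lemma}\label{L:univ}
Let $\Lambda$ be $R$, $\k$ or $\K$. Let $\A$ be a deformation over $B=\Lambda[\hbar,t_1,\dots,t_n]$ whose Kodaira--Spencer classes form a basis of $\bigoplus_mD_m(\Lambda)$. Then $\A$ is universal: every deformation over a base $B'$ with $B'_0=\Lambda$ is isomorphic to $\A\otimes_BB'$ for a unique graded $\Lambda[\hbar]$-algebra map $B\to B'$.
\end{Lemma}

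\begin{proof}
Suppose that the images of the $t_i$ of degree less than $m$ have been chosen, and that the two structures agree in degrees less than $m$. By \eqref{eq:MC}, their terms of degree $m$ differ by a cocycle. Its class lies in $D_m(B'_m)=D_m(\Lambda)\otimes_\Lambda B'_m$. Exactly one choice of the images of the $t_i$ of degree $m$ makes this class zero. Exactly one change of identification by an element of $C^0_m(B'_m)$ then makes the terms of degree $m$ equal.

Such a change is the identity in degrees less than $m$, so the process converges. The uniqueness at each stage gives uniqueness of the map.
\end{proof}

In particular $\U'$ is universal over $\K$, by Corollaries~\ref{C:zero} and~\ref{C:exact}. Choose a homogeneous basis $\kappa_1,\dots,\kappa_n$ of $\bigoplus_mD_m(R)$. From now on
\[
B=R[\hbar,t_1,\dots,t_n],\qquad\text{where $\deg t_i=m$ if $\kappa_i\in D_m(R)$.}
\]

\begin{Theorem}\label{T:univ}
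There is a deformation $\U$ over $B$ with Kodaira--Spencer classes $\kappa_1,\dots,\kappa_n$. It is universal, and so are $\U_\k$ and $\U_\K$. In particular, there is an isomorphism
\begin{equation}\label{eq:BK}
B_\K\cong\K[\z^*]^W[\hbar]
\end{equation}
which identifies $\U_\K$ with $\U'$.
\end{Theorem}

\begin{proof}
Suppose that $s_0,\dots,s_{m-1}$ have been found, so that we have a deformation over $B/B_{\geq m}$. After extending scalars to $\K$, it is induced from $\U'$. The base of $\U'$ is a polynomial ring, so the classifying map lifts to a map into $B_\K$. Hence \eqref{eq:MC} has a solution $s'\in C^1_m(B_m\otimes\K)$.

Since $\theta_m$ has coefficients in $B_m$, the image of $s'$ in $C^1_m(B_m\otimes(\K/R))$ is a cocycle. The functor of cocycles is an extension of $D_m$ by $C^0_m$, so it is exact by Corollary~\ref{C:exact}. Therefore this image lifts to a cocycle $s''\in C^1_m(B_m\otimes\K)$. The difference $s_m=s'-s''$ lies in $C^1_m(B_m)$ and solves \eqref{eq:MC}.

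The variables $t_i$ of degree $m$ do not occur in $\theta_m$. So we may replace their coefficients in $s_m$ by cocycles representing the $\kappa_i$. This constructs $\U$. The remaining statements follow from Lemma~\ref{L:univ} and Corollary~\ref{C:exact}.
\end{proof}

\subsection{Central characters}

Put $B^0=B/(\hbar)$ and $B^1=B/(\hbar-1)$. For a point $b$ of $\Spec B$, the fibre $\U_b$ is a filtered algebra whose associated graded algebra is a base change of $A$. Graded $\k[\hbar]$-algebra maps $B_\k\to\k[\hbar]$ correspond to $\k$-points of $\Spec B^1$. So Lemma~\ref{L:Rees} and Theorem~\ref{T:univ} give a bijection
\begin{equation}\label{eq:points}
(\Spec B^1)(\k)\xrightarrow{\ \sim\ }\Quant^GA_\k,\qquad b\longmapsto\U_b .
\end{equation}

\begin{Lemma}\label{L:section}
The map $\Spec(\U_\k/\hbar\U_\k)\to\Spec B^0_\k$ has a section whose composite with the moment map is a closed embedding $\Spec B^0_\k\to\Sc_{\chi,\k}$, taking $0$ to $\chi$. On each fibre, the moment map is unramified at this section.
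\end{Lemma}

\begin{proof}
Let $E$ be the restriction of $\U_\k/\hbar\U_\k$ to $\Sc_\chi$. It is flat over $B^0_\k$ by Lemma~\ref{L:slice}(3). It is Kazhdan graded, and its degrees are bounded below because it is finite over $B_\k^0[\Sc_\chi]$. Its fibre at $0$ is the algebra $\k^N$ of functions on the preimage of $\chi$ in $\tO_\k$, placed in degree $0$. Hence $E\cong(B^0_\k)^N$.

The factor belonging to $x_0$ gives the section. The fibres of $E$ are reduced, which gives the last statement. The resulting graded map $\Spec B^0_\k\to\Sc_{\chi,\k}$ has differential $\delta$ at the origin. This is injective by Lemma~\ref{L:delta}, so the map is a closed embedding.
\end{proof}

The $G$-invariants of $A\otimes B_m$ are $B_m$, so $\U^G=B$. Hence $\Phi$ maps the Rees algebra $Z_\hbar$ of $Z$ to $B$.

\begin{Proposition}\label{P:finite}
The ring $B$ is finite over $Z_\hbar$.
\end{Proposition}

\begin{proof}
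The graded pieces of $B$ have finite rank. By Nakayama's lemma and Section~\ref{ss:centre}, it suffices to show that the origin is the only point $b\in(\Spec B^0)(\k)$ at which all invariants of positive degree vanish.

The image $\eta\in\Sc_{\chi,\k}$ of such a point is nilpotent. Its orbit lies in the image of $\Spec\U_b$, which has dimension $d$. By Lemma~\ref{L:slice}(4), $\eta=\chi$. So $b=0$ by Lemma~\ref{L:section}.
\end{proof}

\subsection{Classification of quantizations}

\begin{proof}[Proof of Theorem A]
By \eqref{eq:BK} we have $B^1_\K=\K[\z^*]^W$. By Theorem~\ref{T:zero}(2), the centre $Z$ acts on the fibre at $\zeta$ through the highest weight $\gamma+\zeta-\rho$.

Choose $\zeta_0\in\z^*_\K$ such that
\begin{equation}\label{eq:nu}
\nu_0:=\gamma+\zeta_0-\rho\ \in\ \t^*_{\bR}.
\end{equation}
Any $\zeta_0$ lying over an $R$-point of the affine space $\Spec B^1$ will do, because $R[\t^*]$ is finite over $Z$. Move the origin of $\z^*_\K$ to $\zeta_0$. In the new coordinate $W$ acts by
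\[
w\bullet\zeta=w(\zeta+\zeta_0)-\zeta_0,
\]
and the central character at $\zeta$ is $\nu_0+\zeta$.

The lattice $X^*(L)$ is a direct summand of $X^*(T)$. So $\zeta\mapsto\nu_0+\zeta$ is a closed embedding $\z^*_{\bR}\to\t^*_{\bR}$, and the polynomial ring $\bR[\z^*]$ is integral over $Z$. Being integrally closed, it is the integral closure of the image of $Z$ in $\K[\z^*]$. In particular, it is stable under $W_\bullet$.

In the same way, by Proposition~\ref{P:finite}, the polynomial ring $B^1_{\bR}$ is the integral closure of the image of $Z$ in $\K[\z^*]^{W_\bullet}$. Therefore
\begin{equation}\label{eq:B1}
B^1_{\bR}=\bR[\z^*]^{W_\bullet}.
\end{equation}
For a finite group of any order acting on a commutative ring, the geometric points of the invariant ring are the orbits on the geometric points of the ring. So $(\Spec B^1)(\k)=\z_\k^*/W_\bullet$. Together with \eqref{eq:points}, this proves (1).

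Since $Z\otimes\k=U(\g_\k)^{G_\k}$, the first assertion of (2) follows by reducing $\nu_0$ modulo the maximal ideal of $\bR$. Part (3) holds for the family $\U/(\hbar-1)\U$.

It remains to show that $\zeta_0=0$ satisfies \eqref{eq:nu} when $p$ is odd. Consider the quantization of $\K[\tO_L]$ in Theorem~\ref{T:zero}(2). Pass to the opposite algebra, change the sign of $\Phi$ on $\Lie L_\K$, and twist $\iota$ by $\sqrt{-1}\in\Gm$. The result is again such a quantization. By uniqueness, $-w\gamma=\gamma$ for some $w$ in the Weyl group of $L$.

Now take any $\zeta_0$ satisfying \eqref{eq:nu}. As $p$ is odd, $\gamma+\zeta_0$ lies in $\t^*_{\bR}$. So does $-w(\gamma+\zeta_0)=\gamma-\zeta_0$. Hence $\gamma$ and $\gamma-\rho$ lie in $\t^*_{\bR}$.
\end{proof}

\begin{Remark}\label{R:GL}
Let $G=\GL_N$, with $p$ arbitrary. Then $\tO_L=\{0\}$, the block sizes of $L$ form the transpose of the partition of $\O$, and $W=N_G(L)/L$. Moreover $\gamma=\rho_L$, the half-sum of the positive roots of $L$. We may take $\zeta_0=\rho-\rho_L$. This gives $\nu_0=0$ and the usual dot-action, as in \cite{ATW}.
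\end{Remark}

\begin{Remark}
If $\cO_\k$ is not normal, Theorem~A classifies the Hamiltonian quantizations of its normalisation. We make no claim about quantizations of the smaller ring $\k[\cO_\k]$, or about quantizations without a Hamiltonian structure.
\end{Remark}

\section{The orbit method}\label{S:orbit}

We first describe the commutative fibres of the universal families. There is no restriction on $p$ at this point. By universality, $\Aut(\tO/\O)$ acts on $B$ by graded $R[\hbar]$-algebra automorphisms. We write $B^0(\tO)$ to show the dependence on the cover.

\begin{Proposition}\label{P:classical}
For $b\in(\Spec B^0)(\k)$, the variety $\Spec\U_b$ has an open orbit $\tO_b$. This orbit is a cover of a coadjoint orbit, and $\U_b=\k[\tO_b]$. The assignment $b\mapsto\tO_b$ induces a bijection
\[
\coprod_{\tO}\ (\Spec B^0(\tO))(\k)\big/\Aut(\tO/\O)\ \xrightarrow{\ \sim\ }\ \{\text{covers of coadjoint $G_\k$-orbits}\}/\!\cong,
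\]
where $\tO$ runs over the isomorphism classes of nilpotent covers.
\end{Proposition}

\begin{proof}
Since $\gr\U_b=A_\k$, the algebra $\U_b$ is a normal domain of dimension $d$, finite over $S(\g_\k)$. Lemma~\ref{L:section} provides a point at which the moment map is unramified, lying over some $\eta\in\Sc_{\chi,\k}$. The orbit of $\eta$ has dimension at least $d$, by Lemma~\ref{L:slice}(4). So the orbit $\tO_b$ of this point is open, is \'etale over $G_\k\cdot\eta$, and is the whole preimage of $G_\k\cdot\eta$. The boundary of a coadjoint orbit has codimension at least $2$, so $\U_b=\k[\tO_b]$.

\smallskip\noindent\textbf{Injectivity.}
We claim that $u\in\U_b$ has filtered degree at most $m$ if and only if it satisfies an equation
\[
u^l+\Phi(c_1)u^{l-1}+\dots+\Phi(c_l)=0,\qquad c_i\in S(\g_\k),\quad\deg c_i\leq im .
\]
Such an equation exists for $u$ of degree at most $m$, because the Rees algebra of $\U_b$ is finite over that of $S(\g_\k)$. If $u$ had larger degree, the equation would make its symbol nilpotent. This proves the claim.

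So an isomorphism of covers preserves the filtrations, and it induces an isomorphism between the corresponding nilpotent covers. Apply universality to the Rees algebras, viewed as deformations with $\hbar=0$. It shows that the two parameters differ by an element of $\Aut(\tO/\O)$.

\smallskip\noindent\textbf{Surjectivity.}
Identify $\g^*$ with $\g$. After conjugation, a given element of $\g_\k$ has Jordan decomposition $s_\k+e_\k$ with $s_\k\in\t_\k$. The centraliser of $s_\k$ is the special fibre of a Levi subgroup $M$, and it is again standard. The simple roots are linearly independent modulo $p$, so $s_\k$ lifts to an element $s$ of the centre of $\Lie M$. We may assume that $e_\k$ lifts to a balanced section $e\in\Lie M$.

By Section~\ref{ss:covers}, applied to $M$, any cover of the orbit of $s_\k+e_\k$ is the special fibre of a smooth scheme $V=G/H'$, with $H'$ open and closed in $M^e$. The map $V\to\g$, $g\mapsto g\cdot(s+e)$, is quasi-finite, and $V_\K$ is a cover of the orbit of $s+e$.

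By Theorem~\ref{T:zero}(5), we have $\K[V_\K]\cong\U_b$ for some nilpotent cover $\tO$ and some $\K$-point $b$ of $\Spec B^0(\tO)$. The ring $S(\g)^G$ acts on this fibre by evaluation at $s+e$, with values in $R$. By Proposition~\ref{P:finite}, $b$ is defined over the ring of integers $R'$ of a finite extension of the fraction field of $R$. We enlarge this extension so that the isomorphism is defined over it too.

Over $R'$ the algebra $\U_b$ is finite over $S(\g)$. It is a normal domain, because $A\otimes R'$ is one. Its elements are rational functions on the normal scheme $V_{R'}$ which are integral over $S(\g)$, so they are regular. This gives an equivariant, birational, quasi-finite map $V_{R'}\to\Spec\U_b$. It is an open embedding by Zariski's main theorem. On special fibres it identifies $V_\k$ with the open orbit attached to the reduction of $b$.
\end{proof}

\begin{proof}[Proof of Theorem B]
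A pair $(\A,\Phi)$ determines the nilpotent cover which it quantizes, and it determines $\iota$ up to $\Aut(\tO/\O)$. So \eqref{eq:points} gives
\[
\mathfrak Q(G_\k)=\coprod_{\tO}\ (\Spec B^1(\tO))(\k)\big/\Aut(\tO/\O).
\]
As $p$ is odd, we take $\zeta_0=0$ in \eqref{eq:B1} and obtain $B^1_{\bR}=\bR[\z^*]^W$.

By Theorem~\ref{T:zero}(2) and homogeneity, $S(\g)^G$ acts on the fibre of $\U'$ at $\zeta$ and $\hbar=0$ by evaluation at $\zeta$. So the integral closure argument which gave \eqref{eq:B1} also gives $B^0_{\bR}=\bR[\z^*]^W$.

The resulting isomorphism $B^0_{\bR}\cong B^1_{\bR}$ commutes with $\Aut(\tO/\O)$, because it does so over $\K$ by Theorem~\ref{T:zero}(4). Passing to $\k$-points and applying Proposition~\ref{P:classical} gives the bijection. It sends the cover with parameter $\zeta\in\z_\k^*/W$ to $\A_\zeta$, and a nilpotent cover has parameter $0$.
\end{proof}

\end{document}
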